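\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathcal H^h}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathscr T}
\newcommand{\Co}{\mathscr C}
\newcommand{\supp}{\operatorname{supp}}

\title{The Besicovitch--Federer projection theorem\\ in Carnot groups of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
This paper asks whether rectifiability in Carnot groups can be recognized from projections. We work in codimension one, with sets of finite measure and positive lower density.

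First, we prove that in every Carnot group of step two that does not have the first Heisenberg group as a quotient, such a set is purely unrectifiable if and only if almost every horizontal line misses it.

Second, we show that the algebraic condition is sharp: the statement fails in every Carnot group with that quotient.

As an application, in the former groups we characterize the $\mathscr P$-rectifiable measures of codimension one by the absolute continuity of their projections.

\section{Introduction}

In Euclidean space the rectifiability of a set of finite measure can be read from its blow-ups, from its densities, or from its projections. The third criterion is the theorem of Besicovitch and Federer \cite{Bes,Fed47}. In codimension one it says that a set of finite measure is purely unrectifiable exactly when almost every line misses it. Unlike the other two, this criterion makes no reference to small scales.

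In Carnot groups the first criterion is available. Following the work of Mattila, Serapioni and Serra Cassano on Heisenberg groups \cite{MSS}, Antonelli and Merlo \cite{AM} proved in every Carnot group that flat complemented tangents are equivalent to coverings by intrinsically differentiable graphs. They call a measure \emph{$\mathscr P_h$-rectifiable} if, at almost every point, it has positive lower and finite upper $h$-density and all its tangent measures are Haar measures of a single homogeneous subgroup. Their area formula shows that rectifiable sets have projections of positive measure. The present paper is about the converse.

Projections in Heisenberg groups have been studied mostly for their effect on dimension \cite{BDFMT,FO,Har}. Two lines of work come closer to our question. Hovila \cite{Hov} proved a Besicovitch--Federer theorem for the horizontal projections of $\mathbb H^n$, which detects the Euclidean rectifiability of the image of a set in $\R^{2n}$. Chousionis, F\"assler and Orponen \cite{CFO}, and then F\"assler, Orponen and Rigot \cite{FOR}, obtained big pieces of intrinsic Lipschitz graphs from big vertical projections, for Ahlfors regular sets already known to be flat at most scales. See also the survey \cite{MatS}. We know of no published result that derives rectifiability in codimension one from projections alone in a non-Abelian Carnot group.

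The Euclidean proofs meet three obstacles. Two points are in general not joined by a horizontal line. The projection of a ball is a box whose shear depends on the position of the ball, and the usual covering lemmas do not apply to such boxes. Finally, one cannot in general slice by planes as in \cite{Whi}: in the seven-dimensional quaternionic Heisenberg group no two independent horizontal vectors commute.

\begin{definition}
Let $\G$ be a Carnot group with layers $V_1,V_2,\dots$ and Hausdorff dimension $h+1$. For a unit vector $e\in V_1$, let $\W_e=e^\perp\oplus V_2\oplus\cdots$ be the \emph{vertical hyperplane} orthogonal to $e$. Let $P_e:\G\to\W_e$ be the projection whose fibers are the horizontal lines $p\cdot\R e$, and let $|\cdot|$ denote Lebesgue measure.

A \emph{$C^1_{\rm H}$ hypersurface} is locally the zero set of a function with continuous non-vanishing horizontal gradient. A measure is \emph{rectifiable} if it is concentrated on countably many of these. A set is \emph{purely unrectifiable} if it meets each of them in an $\Hh$-null set.
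\end{definition}

\subsection{Main results}

Our main result identifies the groups of step two in which the projection theorem holds. Its proof is completed at the end of Sections \ref{sec:rect} and \ref{sec:example}.

\begin{theorem}\label{thm:main}
Let $\G$ be a Carnot group of step two. The following are equivalent.
\begin{enumerate}
\item The first Heisenberg group $\mathbb H^1$ is not a quotient of $\G$.
\item Let $E\subseteq\G$ be any Borel set such that $\Hh(E)<\infty$ and $\liminf_{r\to0}r^{-h}\Hh(E\cap B(x,r))>0$ for $\Hh$-almost every $x\in E$. Then $E$ is purely unrectifiable if and only if $|P_e(E)|=0$ for almost every $e$.
\end{enumerate}
\end{theorem}

Quotients are meant in the category of Carnot groups. Item 1 holds in every H-type or M\'etivier group other than $\mathbb H^1$, and in products of such groups. The same condition appears, for different reasons, in the study of hypergenerated groups \cite{LNR}.

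The second result adds a projection criterion to the characterizations of \cite{AM}. It is proved in Section \ref{sec:appl}.

\begin{theorem}\label{thm:measures}
Let $\G$ have step two and no quotient $\mathbb H^1$. Let $\phi$ be a Radon measure with positive lower and finite upper $h$-density $\phi$-almost everywhere. The following are equivalent.
\begin{enumerate}
\item $\phi$ is $\mathscr P_h$-rectifiable.
\item $\phi$ is rectifiable.
\item $(P_e)_\#\phi$ is absolutely continuous for almost every $e$.
\item Whenever $\phi(A)>0$, we have $|P_e(A)|>0$ for a set of directions $e$ of positive measure.
\end{enumerate}
\end{theorem}

The algebraic condition is necessary in every step.

\begin{proposition}\label{prop:example}
Let $\G$ be a Carnot group that has $\mathbb H^1$ as a quotient. There is a purely unrectifiable Borel set $E\subseteq \G$, with $\Hh(E)<\infty$ and positive lower density at each of its points, such that $|P_e(E)|>0$ for a set of directions of positive measure. In $\mathbb H^1$ it can be taken compact and Ahlfors regular.
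\end{proposition}

Two questions are left open. The classical theorem has no hypothesis on the lower density. Our proof uses this hypothesis in an essential way, and we do not remove it. We also do not treat groups of higher step without a quotient $\mathbb H^1$.

Let us outline the proof of 1.$\Rightarrow$2. in Theorem \ref{thm:main}. If many lines meet $E$, then near a suitable point the projections along a fixed set $\Theta$ of directions have bounded density, up to an error of small mass. The blow-ups therefore lie in a compact class $\T$ of Ahlfors regular measures with bounded projections along $\Theta$. The main difficulty is that $\Theta$ is merely a set of positive measure. Shrinking it around a density point does not help, because narrow cones cannot be normalized by automorphisms.

In Section \ref{sec:vertical} we prove that the tangents of the measures in $\T$ are almost everywhere invariant under $V_2$. The tool is boundary uniqueness for holomorphic functions, applied along the Heisenberg subgroups of $\G$. Such tangents are Euclidean objects, and they are rectifiable by the classical theorem.

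In Section \ref{sec:rect} we prove that rectifiability passes from the blow-ups to the set. We use this twice, first for the measures in $\T$ and then for $E$. The point is that averaging over horizontal lines gains two derivatives, so oscillations of the projection of one piece of $E$ cannot be cancelled by distant pieces. By orthogonality there is then a ball in which they are negligible. In that ball every failure of the cone condition places two sheets of $E$ on the same lines, and too many failures contradict the bound on the projections.

The use of $L^2$ bounds on projections is inspired by \cite{MO}, and the pigeonholing over separated scales by \cite{Tao}. Bounding multiplicities by counting bad scales goes back to Jones and to David and Semmes, see \cite{DS}.

\section{Preliminaries}

\subsection{Carnot groups and hypersurfaces}

Until Section \ref{sec:example}, $\G=V_1\oplus V_2$ has step two, with product
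$$(v,z)\cdot(v',z')=(v+v',\,z+z'+\tfrac12[v,v'])$$
and dilations $\delta_r(v,z)=(rv,r^2z)$. Our statements do not depend on the homogeneous distance. We use the one induced by $\|(v,z)\|=\max\{|v|,\varepsilon_0|z|^{1/2}\}$, with $\varepsilon_0$ small. Closed and open balls are denoted by $B(p,r)$ and $U(p,r)$.

For $\lambda\in V_2^*$ put $\omega_\lambda(v,v')=\lambda([v,v'])$. We assume that
\begin{equation}\tag{H}
\omega_\lambda\text{ has rank at least $4$ for every }\lambda\neq0 .
\end{equation}
This is item 1 of Theorem \ref{thm:main}. Indeed, if $\omega_\lambda$ has rank two then $\G/(\ker\omega_\lambda\oplus\ker\lambda)\cong\mathbb H^1$. Conversely, a quotient map onto $\mathbb H^1$ pulls the area form back to some $\omega_\lambda$ of rank two.

A signed measure $\sigma$ is \emph{$C$-bounded} if $|\sigma|(B(p,r))\le Cr^h$ for all $p,r$. Its blow-ups are $\sigma_{x,r}(A)=r^{-h}\sigma(x\cdot\delta_rA)$. Functions are identified with absolutely continuous measures. The \emph{central spectrum} of a function is the set of frequencies $\lambda$ in the support of its Fourier transform in $z$.

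Besides the density theorems for Hausdorff measures \cite[2.10.19]{Fed}, we use the following facts. The first two hold in any step.
\begin{itemize}
\item[(F1)] $|P_e(A)|\le C\Hh(A)$. Left translations and $\delta_r$ permute the lines of direction $e$, and multiply their measure by $1$ and $r^h$ respectively \cite{FS}.
\item[(F2)] The blow-ups of a $C^1_{\rm H}$ hypersurface $\Sigma$ at $x$ converge to a vertical hyperplane $T_x\Sigma$. If $e\notin T_x\Sigma$, then a subset of $\Sigma$ close to $x$ is $\Hh$-null if and only if its image under $P_e$ is null \cite{FSSCa,AM}. By the density theorem, if $\nu$ is Ahlfors $h$-regular, then at $\nu$-almost every $x\in\Sigma$ all limits of blow-ups of $\supp\nu$ lie in $T_x\Sigma$.
\item[(F3)] In step two, an intrinsic Lipschitz graph of codimension one is covered, up to an $\Hh$-null set, by countably many $C^1_{\rm H}$ hypersurfaces \cite{FSSCb,FMS}.
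\item[(F4)] A purely unrectifiable subset of $\R^m$ with finite $\mathcal H^{m-1}$ measure has null projection along almost every direction \cite[Theorem 18.1]{Mat}.
\end{itemize}

\subsection{Measures with bounded projections}

Fix a unit vector $X\in V_1$, and put $W=X^\perp$, $\W=W\oplus V_2$ and $t(v,z)=\langle v,X\rangle$. We parametrize directions by $\theta\in X+W$ and set
$$\Pi_\theta(p)=p\cdot(-t(p)\theta)\in\W,\qquad I_\theta\sigma(p)=\int_\R\sigma(p\cdot s\theta)\,ds .$$
The map $(w,s)\mapsto w\cdot s\theta$ preserves Lebesgue measure, and $I_\theta\sigma(p)$ depends only on $\Pi_\theta(p)$.

Fix $a,\Lambda>0$ and let $\kappa=\min\{1,c_0a/\Lambda\}$, where $c_0=c_0(\G)$ is chosen in Lemma \ref{lem:class}. Put
$$\Co=\{p:\|\Pi_Xp\|\le\kappa|t(p)|\},\qquad \Omega=\{\theta\in X+W:\|\Pi_X\theta\|<\kappa/2\}.$$
A set $A$ such that $x^{-1}y\notin\Co$ for all distinct $x,y\in A$ is an intrinsic Lipschitz graph. By homogeneity and continuity, for every $A\ge 1$ there is $A'\ge2$ such that
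\begin{equation}\label{eq:cone}
\theta\in\Omega,\quad \|u\|,\|u'\|\le Ar,\quad |s|\ge A'r\quad\Longrightarrow\quad p:=u\cdot s\theta\cdot u'\in\operatorname{int}\Co,\quad |t(p)-s|\le|s|/4 .
\end{equation}
Finally, fix a non-empty compact set $\Theta\subset\Omega$ that is the support of Lebesgue measure restricted to it.

\begin{definition}
The class $\T$ consists of the positive $1$-bounded measures $\nu$ with $0\in\supp\nu$ such that $\nu(B(p,r))\ge ar^h$ for all $p\in\supp\nu$ and $r>0$, and $(\Pi_\theta)_\#\nu$ has density at most $\Lambda$ for every $\theta\in\Theta$. A measure is \emph{vertical} if it is invariant under translations by $V_2$. The vertical elements of $\T$ form the class $\T_0$.
\end{definition}

Both classes are weak* compact and invariant under blow-ups centered on the support. Weak* convergence in $\T$ implies Kuratowski convergence of the supports.

\begin{lemma}\label{lem:class}
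(i) If $c_0$ is small and $\nu\in\T$ is supported in a vertical hyperplane, then this hyperplane meets $\Co$ only at $0$. (ii) Every measure in $\T_0$ is rectifiable.
\end{lemma}

\begin{proof}
(i) Let the hyperplane be $\W_n$ and let $\theta\in\Theta$. Then
$$a\le\nu(B(0,1))\le\Lambda|\Pi_\theta(\W_n\cap B(0,1))|\le C\Lambda|\langle n,\theta\rangle|.$$
Since $|\theta-X|<\kappa/2$, we get $|\langle n,X\rangle|>\kappa$ for small $c_0$. The claim follows because $|v-tX|\le\kappa|t|$ on $\Co$.

(ii) We have $\nu=\bar\nu\otimes dz$, where $\bar\nu$ is Ahlfors regular of codimension one in $V_1$ and has absolutely continuous projections along $\Theta$. By (F4) its support has no purely unrectifiable part of positive measure. The preimage in $\G$ of a $C^1$ hypersurface of $V_1$ is a $C^1_{\rm H}$ hypersurface.
\end{proof}

\subsection{A smoothing estimate}

For a measure $\nu$, a function $\sigma\in C_c^\infty(\G)$ and weights $\chi,\gamma$, define the \emph{incidence form}
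$$\I(\nu,\sigma;\chi,\gamma)=\iiint\sigma(p\cdot s\theta)\,\chi(\theta)\gamma(s)\,ds\,d\theta\,d\nu(p).$$
Thus $\I(\nu,\sigma;\chi,1)=\iint\chi(\theta)I_\theta\sigma\,d\nu\,d\theta$, and
$$\I(\nu,\sigma;\chi,\gamma(\cdot/r))=r^h\I(\nu_{x,r},\sigma_{x,r};\chi,\gamma).$$
Let $\mathcal L=-\sum X_j^2$ be the left-invariant sub-Laplacian, and put $\|f\|_{-1}=\|(1+\mathcal L)^{-1/2}f\|_2$.

\begin{lemma}\label{lem:smoothing}
If $\chi\in C_c^\infty(\Omega)$ and $\gamma\in C_c^\infty(\R\setminus\{0\})$, then $|\I(\nu,\sigma;\chi,\gamma)|\le C_{\chi,\gamma}\|\nu\|_{-1}\|\sigma\|_{-1}$.
\end{lemma}

\begin{proof}
We have $\I=\int T\sigma\,d\nu$, where $T\sigma(p)=\int_{V_1}\sigma(p\cdot u)k(u)\,du$ and $k\in C_c^\infty(V_1)$. Since $\|(1+\mathcal L)^{1/2}f\|_2^2=\|f\|_2^2+\sum\|X_jf\|_2^2$, it suffices to show that $T$, $X_jT$, $TX_l$ and $X_jTX_l$ are bounded on $L^2$.

After a Fourier transform in $z$, the operator $T$ becomes the twisted convolution (see \cite{Fol})
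$$T_k^\lambda f(v)=\int f(v+u)e^{\frac i2\omega_\lambda(v,u)}k(u)\,du .$$
Composing with $X_j$ on either side replaces $k$ by $-\partial_jk\pm\frac i2\omega_\lambda(X_j,\cdot)k$, which costs a factor $1+|\lambda|$. So we need only prove $\|T_k^\lambda\|\le C(1+|\lambda|)^{-2}\|k\|_{C^5}$ for $k$ supported in a fixed ball.

Now $(T_k^\lambda)^*T_k^\lambda=T^\lambda_{k'}$, where
$$k'(y)=\int\overline{k(u)}\,k(u+y)e^{-\frac i2\omega_\lambda(u,y)}\,du .$$
This function is supported in a fixed ball, and integration by parts gives $|k'(y)|\le C\|k\|_{C^5}^2(1+|\omega_\lambda(\cdot,y)|)^{-5}$. By (H) and compactness, $\omega_\lambda$ has four singular values larger than $c|\lambda|$. Hence $\|T^\lambda_{k'}\|\le\|k'\|_1\le C\|k\|_{C^5}^2(1+|\lambda|)^{-4}$.
\end{proof}

\begin{corollary}\label{cor:cont}
Fix $\chi,\gamma$ as above, a constant $C_1$ and a ball $B$. Let $\nu$ range over the positive $1$-bounded measures, and $\sigma$ over the $C_1$-bounded functions in $C_c^\infty(B)$. Then $\I(\nu,\sigma;\chi,\gamma)$ is weak* continuous in $\nu$, uniformly in $\sigma$. Moreover it tends to $0$, uniformly in $\nu$, when $\sigma\rightharpoonup0$.
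\end{corollary}

\begin{proof}
We may cut $\nu$ off outside a fixed ball. The heat kernel is a Schwartz function with the usual scaling. So a $C$-bounded measure $\rho$ supported in a fixed ball satisfies $\langle e^{-\tau\mathcal L}\rho,\rho\rangle\le C'\tau^{-1/2}$. Since
$$\|\rho\|_{-1}^2=\int_0^\infty e^{-\tau}\langle e^{-\tau\mathcal L}\rho,\rho\rangle\,d\tau,$$
these norms are uniformly bounded, and by dominated convergence they tend to $0$ when $\rho\rightharpoonup0$. Apply Lemma \ref{lem:smoothing}.
\end{proof}

\section{From bounded projections to vertical invariance}\label{sec:vertical}

In this section we show that the projections along $\Theta$ detect every non-zero central frequency. We then draw two consequences, Propositions \ref{prop:tangents} and \ref{prop:sheets}.

\subsection{A holomorphic family of test functions}

For $\mathbf e=(e_1,e_2)\in V_1\times V_1$ put $e_\tau=\cos\tau\,e_1+\sin\tau\,e_2$ and
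$$T_{\mathbf e}=\{\tau\in\R/\pi\mathbb Z:e_\tau\in\R\Theta\}.$$
By Fubini's theorem, the set $\mathscr A$ of pairs with $|T_{\mathbf e}|>0$ has positive measure.

Let $\mathbf e\in\mathscr A$. Let $\Psi$ be a non-zero Schwartz function with compact central spectrum, on which $\beta:=\omega_\lambda(e_1,e_2)$ is positive. Choose $k\in C_c^\infty((0,\infty))$ equal to $\beta/4\pi^2$ on the resulting range of $\beta$, and put $f(\xi)=\int k(\beta)e^{i\beta\xi}d\beta$. This entire function decays rapidly in the closed upper half-plane.

For $u=u_1+iu_2\in\mathbb C$ and $s\in\R$ write $n(u,s)=(u_1e_1+u_2e_2,\,s[e_1,e_2])$. These points form a copy of $\mathbb H^1$. For $|\zeta|\le1$ define
$$\Phi_\zeta(p)=\iint\Psi\big(p\cdot n(u,s)^{-1}\big)\,f\big(s+\tfrac i4(|u|^2-\zeta u^2)\big)\,du\,ds .$$
This is holomorphic in $\zeta$ and continuous up to the boundary, and $\Phi_0$ is a Schwartz function. Let $\mathscr F$ be the set of all functions $\Phi_0$ obtained in this way. Put $\zeta_\tau=e^{-2i\tau}$.

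\begin{lemma}\label{lem:privalov}
(i) Let $\tau\in T_{\mathbf e}$, with $e_\tau$ parallel to $\theta\in\Theta$. Then $\Phi_{\zeta_\tau}=g\circ\Pi_\theta$, where $g$ is a Schwartz function on $\W$ whose central spectrum is contained in that of $\Psi$.

(ii) Let $\nu_i\rightharpoonup\nu$ be positive, $1$-bounded, compactly supported measures whose projections along $\Theta$ have density at most $\Lambda$. If $\int\Phi_{\zeta_\tau}d\nu_i\to0$ for almost every $\tau\in T_{\mathbf e}$, then $\int\Phi_0\,d\nu=0$.
\end{lemma}

\begin{proof}
Rotating the variable $u$, we may assume $\tau=0$. Write $n(u,s)=n(iu_2,s')\cdot u_1e_1$, where $s'=s+\frac12u_1u_2$. The argument of $f$ is
$$\xi=s'+\tfrac i2u_2^2+\tfrac i4(1-\zeta)u^2 .$$
For $\zeta=1$ it does not depend on $u_1$. So $\Phi_1$ is the integral of a Schwartz function along the lines of direction $e_1$, and (i) follows.

Let $D_\tau$ be the convex hull of $\zeta_\tau$ and the disc $\{|\zeta|\le1/2\}$. On $D_0$ we have $|1-\zeta|\le3(1-|\zeta|)$, while $\operatorname{Im}\xi\ge\frac14(1-|\zeta|)|u|^2$. Hence $|s'+\frac i2u_2^2|\le4|\xi|$, and
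$$|\Phi_\zeta(p)|\le C\iint\big|\Psi\big(p\cdot n(u,s)^{-1}\big)\big|\,(1+|s'|+u_2^2)^{-3}\,du\,ds\qquad\text{for }\zeta\in D_0 .$$
The right side is constant on the lines of direction $e_1$, and its integral over $\W$ is at most $C\|\Psi\|_1$. The constants are uniform in $\tau\in T_{\mathbf e}$.

Therefore the functions $F_i(\zeta)=\int\Phi_\zeta\,d\nu_i$ are uniformly bounded on $D=\bigcup_{\tau\in T_{\mathbf e}}D_\tau$. This is Privalov's domain over a compact set of positive length \cite[Chapter III]{Koo}. Its boundary is a rectifiable Jordan curve, so its harmonic measure $\varpi$ at $0$ is equivalent to arc length. By subharmonicity and Fatou's lemma,
$$\log|F_i(0)|\le\int_{\partial D}\log|F_i|\,d\varpi\longrightarrow-\infty .$$
Finally $F_i(0)\to\int\Phi_0\,d\nu$, because the $\nu_i$ are $1$-bounded.
\end{proof}

\begin{lemma}\label{lem:fock}
A positive $1$-bounded measure $\nu$ that annihilates $\mathscr F$ is vertical.
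\end{lemma}

\begin{proof}
Fix $\lambda_0\ne0$. Since $\mathscr A$ is symmetric in $e_1,e_2$, it has a density point $\mathbf e^0$ with $\omega_{\lambda_0}(e^0_1,e^0_2)>0$. By (H) there is a four-dimensional space $S\ni e_1^0,e_2^0$ on which $\omega_{\lambda_0}$ is non-degenerate.

For $\lambda$ in a small neighborhood $U$ of $\lambda_0$, choose complex structures $J_\lambda$ on $S$ that are compatible with $\omega_\lambda$, depend smoothly on $\lambda$, and satisfy $J_{\lambda_0}e_1^0=e_2^0$. Let $v\mapsto v_S$ be the $\omega_\lambda$-orthogonal projection onto $S$. Define a positive definite form by
$$q_\lambda(v)=\omega_\lambda(v_S,J_\lambda v_S)+|v-v_S|^2 .$$
For a linear map $L:V_1\to\mathbb C$ put $\Psi_\lambda=e^{-q_\lambda/4+L}$. Take $\Psi=\int\alpha(\lambda)e^{i\lambda(z)}\Psi_\lambda(v)\,d\lambda$, with $\alpha\in C_c^\infty(U)$, and take $\mathbf e\in\mathscr A$ close to $\mathbf e^0$. Integrating in $s$, we find
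\begin{equation}\label{eq:Phi0}
\Phi_0=\int\alpha(\lambda)e^{i\lambda(z)}H_{\lambda,\mathbf e}(v)\,d\lambda,\qquad
H_{\lambda,\mathbf e}(v)=\frac\beta{2\pi}\int\Psi_\lambda(v-\mathbf u)\,e^{-\frac i2\omega_\lambda(v,\mathbf u)-\beta|u|^2/4}\,du,
\end{equation}
where $\mathbf u=u_1e_1+u_2e_2$. This Gaussian integral depends analytically on $\mathbf e$, with values in the Schwartz space. So $\nu$ annihilates \eqref{eq:Phi0} for \emph{every} $\mathbf e$ in a neighborhood of $\mathbf e^0$.

We may even let $\mathbf e=\mathbf e(\lambda)$ depend smoothly on $\lambda$. To see this, replace $\alpha(\lambda)$ by $\alpha(\lambda)\rho_\varepsilon(\mathbf e-\mathbf e(\lambda))$, where $\rho_\varepsilon$ is a mollifier. Integrate in $\mathbf e$ and let $\varepsilon\to0$; the functions converge in the Schwartz space.

Suppose now that
\begin{equation}\label{eq:select}
e_1\in S,\qquad e_2=J_\lambda e_1,\qquad L(e_1)=iL(e_2).
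\end{equation}
Then $q_\lambda(\mathbf u)=\beta|u|^2$, and the integrand defining $H_{\lambda,\mathbf e}$ equals $\Psi_\lambda(v)e^{l(\mathbf u)-\beta|u|^2/2}$, where
$$l(\mathbf u)=\tfrac12\omega_\lambda(v,J_\lambda\mathbf u)-\tfrac i2\omega_\lambda(v,\mathbf u)-L(\mathbf u).$$
We have $l(e_1)=il(e_2)$, so $l(e_1)^2+l(e_2)^2=0$. Hence $H_{\lambda,\mathbf e}=\Psi_\lambda$.

The map $e\mapsto L(e)-iL(J_\lambda e)$ is complex linear on $(S,J_\lambda)\cong\mathbb C^2$. Choose $L_0$ so that, for $\lambda=\lambda_0$, this map is non-zero and vanishes at $e^0_1$. After shrinking $U$, for every $L$ near $L_0$ we can solve \eqref{eq:select} with $\mathbf e(\lambda)$ smooth and close to $\mathbf e^0$. Consequently $\nu$ annihilates
$$\int\alpha(\lambda)e^{i\lambda(z)}e^{-q_\lambda(v)/4+L(v)}\,d\lambda$$
for all $L$ in an open set, and then for all $L$ by analyticity.

Superposing imaginary forms $L$, we may replace $e^{L}$ by any $g\in C_c^\infty(V_1)$. The products $\alpha(\lambda)g(v)$ span a dense subspace of $C_c^\infty(U\times V_1)$. So the Fourier transform of $\nu$ in $z$ vanishes over $U$.

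As $\lambda_0\neq0$ was arbitrary, integrating $\nu$ against any $g(v)$ gives a polynomial in $z$. This polynomial is bounded because $\nu$ is $1$-bounded, so it is constant.
\end{proof}

\subsection{Tangent measures and constant projections}

\begin{proposition}\label{prop:tangents}
Let $\nu\in\T$. For $\nu$-almost every $x$, every limit of $\nu_{x,r}$ as $r\to0$ belongs to $\T_0$.
\end{proposition}

\begin{proof}
The statement is local, so we replace $\nu$ by its restriction to a large ball. Fix $\mathbf e,\Psi$ and $\tau\in T_{\mathbf e}$, and let $\theta,g$ be as in Lemma \ref{lem:privalov}(i). Let $F\in L^2(\W)$ be the density of $(\Pi_\theta)_\#\nu$. Then
$$\int\Phi_{\zeta_\tau}\,d\nu_{x,r}=\int_\W F\,g_{x,r},\qquad\text{where } g_{x,r}(w)=r^{-h}g\big(\Pi_\theta\delta_{1/r}(x^{-1}w)\big).$$
Moreover $\langle g_{x,r},g_{x',r}\rangle=r^{-h}\Gamma(\delta_{1/r}(x'^{-1}x))$, where $\Gamma(p)=\int g(w)\overline{g(\Pi_\theta(pw))}\,dw$.

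For $p=(y_0,z_0)\cdot s\theta$, with $(y_0,z_0)\in\W$, Plancherel's theorem in $z$ gives
$$\Gamma(p)=c\iint\hat g(y,\lambda)\overline{\hat g(y+y_0,\lambda)}\,e^{-i\lambda(z_0+s[\theta,y]+\frac12[y_0,y])}\,dy\,d\lambda .$$
On the central spectrum of $g$, the form $\omega_\lambda(\theta,\cdot)$ is a non-zero form on $W$, since $\omega_\lambda(e_1,e_2)>0$. Integrating first in $y$ and then in $\lambda$, we see that $\Gamma$ is a Schwartz function.

As $\nu$ is $1$-bounded, Schur's test yields
$$\int\Big|\int_\W F\,g_{x,r}\Big|^2d\nu(x)\le C\|F\|_2^2 .$$
Here we may replace $F$ by its part with central frequencies $|\lambda|\simeq r^{-2}$. Summing over $r=2^{-k}$, we obtain $\int\Phi_{\zeta_\tau}d\nu_{x,2^{-k}}\to0$ for $\nu$-almost every $x$.

By Fubini's theorem and Lemma \ref{lem:privalov}(ii), for almost every $x$ all limits of $\nu_{x,2^{-k}}$ annihilate $\Phi_0$. Apply this to a countable dense subset of $\mathscr F$ and use Lemma \ref{lem:fock}. Limits along other radii are dilates of these.
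\end{proof}

Let $\mathscr K$ be the set of $\nu\in\T$ with the following properties.
\begin{itemize}
\item[(K1)] $\supp\nu$ has no point $p\in\operatorname{int}\Co$ with $|t(p)|>1$.
\item[(K2)] There are $x,y\in\supp\nu$ with $\|x\|\le2$, $x^{-1}y\in\Co$ and $1/4\le|t(x^{-1}y)|\le4$.
\item[(K3)] $(\Pi_\theta)_\#\nu$ is a multiple of Lebesgue measure for every $\theta\in\Theta$.
\end{itemize}
By (K1) and \eqref{eq:cone}, the maps $\Pi_\theta$ are proper on $\supp\nu$, uniformly in $\nu$ and $\theta\in\Omega$. In particular $\mathscr K$ is compact. The next result says that its elements have at least two sheets, in a uniform way.

\begin{proposition}\label{prop:sheets}
Given $C_1,\delta>0$, there are $c>0$ and $\gamma\in C_c^\infty(\R\setminus\{0\})$, with $0\le\gamma\le1$, such that
$$\I(\nu,\sigma;1_\Theta,\gamma)\ge c$$
for every $\nu\in\mathscr K$ and every non-negative $C_1$-bounded $\sigma\in C_c^\infty(B(0,2))$ with $\int\sigma\ge\delta$.
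\end{proposition}

\begin{proof}
Let $\nu\in\mathscr K$. The functions $g$ of Lemma \ref{lem:privalov}(i) have integral zero. So, by (K3), part (ii) of that lemma applies to $\nu_i=\nu\llcorner B(0,i)$. By Lemma \ref{lem:fock}, $\nu=\bar\nu\otimes dz$.

Let $m_k(\theta)$ be the image of $t^k\bar\nu$ under the map $v\mapsto v-t(v)\theta\in W$. For $g\in C_c^\infty(W)$, properness shows that $\langle m_k(\theta),g\rangle$ is smooth in $\theta\in\Omega$, and
$$\partial_{\theta_j}\langle m_k(\theta),g\rangle=-\langle m_{k+1}(\theta),\partial_jg\rangle .$$
A smooth function that vanishes on $\Theta$ has zero gradient at the density points of $\Theta$, hence on all of $\Theta$. Starting from (K3), we deduce by induction that $m_k(\theta)$ is a polynomial of degree at most $k$ for every $\theta\in\Theta$.

It follows that $\I(\nu,\sigma;1_\Theta,s^2)=\int p_\nu(v)\sigma(v,z)\,dv\,dz$, where
$$p_\nu=\int_\Theta p_\theta\,d\theta,\qquad p_\theta(w+s\theta)=\big(m_2(\theta)-2s\,m_1(\theta)+s^2m_0(\theta)\big)(w).$$
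These are non-negative polynomials of degree at most two, so their zero sets are affine subspaces or empty.

Suppose that $p_\nu$ vanishes on a hyperplane $H$. Then so does $p_\theta$, for some $\theta\in\Theta$ transversal to $H$. Write $H=\{w+\tau(w)\theta\}$. The image of $\big(t(v)-\tau(v-t(v)\theta)\big)^2\bar\nu$ in $W$ is $m_2-2\tau m_1+\tau^2m_0=0$, so $\bar\nu$ is concentrated on $H$. By Lemma \ref{lem:class}(i) this contradicts (K2).

Thus the zero set of $p_\nu$ has codimension at least two, and its preimage in $\G$ is null for every $C_1$-bounded measure. The polynomial $p_\nu$ depends continuously on $\nu$. By compactness, $\I(\nu,\sigma;1_\Theta,s^2)\ge c'>0$ for all $\nu,\sigma$ as in the statement.

By properness, only values $|s|\le s_1$ contribute to these integrals. Also $\I(\nu,\sigma;1_\Theta,1)\le\Lambda|\Theta|\int\sigma\le C$. Choose $s_0$ with $Cs_0^2\le c'/2$, and take $\gamma=1$ on $\{s_0\le|s|\le s_1\}$. Then $s^2\le s_0^2+s_1^2\gamma(s)$ for $|s|\le s_1$, and the claim holds with $c=c'/2s_1^2$.
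\end{proof}

\section{From rectifiable blow-ups to rectifiability}\label{sec:rect}

Let $\mathfrak X$ be the space of pairs formed by a positive $1$-bounded measure and a closed set, with weak* and Kuratowski convergence. It is compact and metrizable. We identify $\nu\in\T$ with $(\nu,\supp\nu)$.

\begin{proposition}\label{prop:transfer}
Let $\T'\subseteq\T$ be a closed set of rectifiable measures. Let $\mu$ be a positive $1$-bounded measure concentrated on a compact set $K$. Let $K'\subseteq K$ be compact and let $x_0\in\supp(\mu\llcorner K')$. Assume the following.
\begin{itemize}
\item[(A1)] If $x_i\in K'$, $x_i\to x_0$ and $r_i\to0$, then every limit of $\big(\mu_{x_i,r_i},\delta_{1/r_i}(x_i^{-1}K)\big)$ belongs to $\T'$.
\item[(A2)] For every $\eta>0$ and every ball $B$ in a sufficiently small neighborhood of $x_0$, the measure $(\Pi_\theta)_\#(\mu\llcorner B)\,d\theta$ on $\W\times\Theta$ is the sum of a density $0\le b\le\Lambda$ and a positive measure of mass at most $\eta\mu(B)$.
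\end{itemize}
Then $K'$ is not purely unrectifiable.
\end{proposition}

We argue by contradiction. Until the end of this proof, $K'$ is assumed to be purely unrectifiable.

\subsection{Bad cubes and multiplicity}

By \cite{KRS} there are nested Borel partitions of $K'$ into \emph{cubes} $Q$ of size $\ell(Q)\in4^{\mathbb Z}$, with centers $z_Q\in K'$, such that
$$K'\cap U(z_Q,\ell(Q)/6)\subseteq Q\subseteq B(z_Q,4\ell(Q)/3).$$
We write $R\subseteq Q$ if $R$ is $Q$ or one of its descendants. We consider only small cubes close to $x_0$. Let $\mathsf b(Q)\in\mathfrak X$ be the blow-up of $(\mu,K)$ at $(z_Q,\ell(Q))$.

For a family of cubes put $\|\mathcal R\|=\sum_{R\in\mathcal R}\ell(R)^h$. For disjoint cubes the balls $U(z_R,\ell(R)/12)$ are disjoint, and by (A1) each has measure at least $c\ell(R)^h$. Hence
\begin{equation}\label{eq:pack}
\|\mathcal R\|\le Cr^h\quad\text{if the cubes of $\mathcal R$ are disjoint, have size at most $r$, and meet a ball of radius $r$.}
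\end{equation}
Call a family \emph{$A$-separated} if the balls $B(z_R,A\ell(R))$ are disjoint. By greedy selection and \eqref{eq:pack}, a disjoint family $\mathcal R$ has a finite $A$-separated subfamily $\mathcal R'$ with $\|\mathcal R'\|\ge c_A\|\mathcal R\|$.

A cube $Q$ is \emph{bad} if there are $x\in Q$ and $y\in K$ such that
$$x^{-1}y\in\Co\qquad\text{and}\qquad \ell(Q)/4\le|t(x^{-1}y)|\le4\ell(Q).$$
Otherwise it is \emph{good}. Let $N(R,Q)$ be the number of bad cubes $S$ with $R\subseteq S\subseteq Q$.

The points of a cube $Q$ that lie in no bad cube $S\subseteq Q$ form an intrinsic Lipschitz graph. By (F3), $\mu$-almost every point of $K'$ therefore lies in infinitely many bad cubes.

For $\psi\in C_c^\infty(\G)$ put $\psi_R(p)=\ell(R)^{-1}\psi(\delta_{1/\ell(R)}(z_R^{-1}p))$. We fix a non-negative $\gamma_1\in C_c^\infty(\{1/3<|s|<3\})$ such that the functions $\gamma_r=\gamma_1(\cdot/r)$, $r\in4^{\mathbb Z}$, sum to $1$ off the origin.

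\begin{lemma}\label{lem:mult}
Let $\psi\in C_c^\infty(\G)$. There are constants $C_\psi,A_\psi$ with the following properties.
\begin{itemize}
\item[(i)] If $\mathcal R$ is a disjoint family, then $\sum_{R\in\mathcal R}|\psi_R|$ is $C_\psi$-bounded.
\item[(ii)] If $\mathcal R$ is a finite $A_\psi$-separated family in $Q$ and $N(R,Q)\le N$ for all $R\in\mathcal R$, then $I_\theta\big(\sum_{R\in\mathcal R}|\psi_R|\big)\le C_\psi9^N$ for all $\theta\in\Omega$.
\item[(iii)] If $\int\psi=0$, then every finite sum $\sigma=\sum c_R\psi_R$, over cubes that need not be disjoint, satisfies
$$\int_\Theta\int_\W|I_\theta\sigma|^2\,dw\,d\theta\le C_\psi\sum c_R^2\,\ell(R)^h .$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) In a ball of radius $r$, the cubes of size at most $r$ are controlled by \eqref{eq:pack}. For each size $\ell>r$, boundedly many cubes contribute, each at most $Cr^{h+1}/\ell$.

(ii) Consider the cubes $R$ for which a given line of direction $\theta$ meets $\supp\psi_R$. If $R\neq R'$ are two of them and $A_\psi$ is large, then \eqref{eq:cone} gives $z_R^{-1}z_{R'}\in\Co$ and $\Delta:=|t(z_R)-t(z_{R'})|\ge\ell(R)$. The ancestor $S\subseteq Q$ of $R$ with $\ell(S)\le\Delta<4\ell(S)$ is then bad. So, for each $R$, the integer $\lfloor\log_4\Delta\rfloor$ takes at most $N$ values as $R'$ varies.

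A finite subset of $\R$ with this property has at most $9^N$ points. Indeed, cut its convex hull, of length $D$, into nine equal intervals. Every point is at distance at least $D/2$ from some other point. So inside each interval the property holds with $N-1$.

(iii) Take $\chi\in C_c^\infty(\Omega)$ with $\chi\ge1_\Theta$. By Lemma \ref{lem:smoothing} and scaling, the left side is at most
$$\sum_r\I(\sigma,\sigma;\chi,\gamma_r)\le C\sum_r r\,\|(1+r^2\mathcal L)^{-1/2}\sigma\|_2^2\le C\langle\mathcal L^{-1/2}\sigma,\sigma\rangle .$$
Let $\sigma_r$ collect the terms with $\ell(R)=r$, and let $E_r^2=\sum_{\ell(R)=r}c_R^2r^h$. Bounded overlap gives $\|\sigma_r\|_2\le Cr^{-1/2}E_r$. Since $\int\psi=0$, the Poincar\'e inequality and duality give $\|\mathcal L^{-1/2}\sigma_r\|_2\le Cr^{1/2}E_r$. Hence
$$|\langle\mathcal L^{-1/2}\sigma_r,\sigma_{r'}\rangle|\le C(r/r')^{1/2}E_rE_{r'}\qquad\text{for }r\le r',$$
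and we conclude by summing.
\end{proof}

\subsection{Generations of isolated bad cubes}

A cube $Q$ is \emph{$L$-isolated} if its $L$ nearest proper ancestors are good. In that case no $y\in K\cap z_Q\Co$ satisfies $\ell(Q)\le|t(z_Q^{-1}y)|\le4^{L+1}\ell(Q)$. By \eqref{eq:cone}, for every $A$ there is $A'$ such that, for an $L$-isolated cube $Q$,
\begin{equation}\label{eq:gap}
p\in K,\quad \theta\in\Omega,\quad p\cdot s\theta\in B(z_Q,A\ell(Q))\quad\Longrightarrow\quad |s|\le A'\ell(Q)\ \text{ or }\ |s|>3\cdot4^L\ell(Q).
\end{equation}
Fix $A_*\ge2$ so large that, for $A=3$, the first alternative forces $p\in B(z_Q,A_*\ell(Q))$. For every cube put
$$\mu_Q=\mu\llcorner B(z_Q,A_*\ell(Q)).$$

A sequence of cubes \emph{shrinks} if $z_{Q_i}\to x_0$ and $\ell(Q_i)\to0$. The \emph{law} of a disjoint family $\mathcal Q_i$ in $Q_i$ is the measure
$$\ell(Q_i)^{-h}\sum_{Q\in\mathcal Q_i}\ell(Q)^h\,\delta_{\mathsf b(Q)}$$
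on $\mathfrak X$. Laws have bounded mass by \eqref{eq:pack}. If $Q_i$ shrinks, their limits are concentrated on $\T'$ by (A1).

\begin{lemma}\label{lem:gen}
Let $Q_i$ be a shrinking sequence with $\inf_i\mu(Q_i)/\ell(Q_i)^h>0$, and let $J\in\mathbb N$. Along a subsequence there are $N\in\mathbb N$, integers $L_i\to\infty$, and finite disjoint families $\mathcal Q_i^0=\{Q_i\},\mathcal Q_i^1,\dots,\mathcal Q_i^J$ with the following properties for $j\ge1$.
\begin{itemize}
\item[(i)] Every $Q\in\mathcal Q_i^j$ is bad and $L_i$-isolated, and $N(Q,Q_i)\le N$.
\item[(ii)] Every $Q\in\mathcal Q_i^j$ lies at least $L_i$ levels below a cube of $\mathcal Q_i^{j-1}$.
\item[(iii)] The union of $\mathcal Q_i^j$ has measure at least $\mu(Q_i)/2$.
\end{itemize}
\end{lemma}

\begin{proof}
For a closed set $F$, let $Z_k(F)$ be the set of points within distance $3\cdot4^{-k}$ of some $x\in F$ for which there is $y\in F\cap x\Co$ with $4^{-k-1}\le|t(x^{-1}y)|\le4^{-k+1}$. The function
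$$\phi_{n,L}(\nu,F)=\nu\Big(B(0,2)\cap\bigcup_{k=n}^{n+L}Z_k(F)\Big)$$
is bounded and upper semicontinuous on $\mathfrak X$.

If $\nu\in\T'$, then at $\nu$-almost every point all tangent measures are supported in a vertical hyperplane, by (F2). By Lemma \ref{lem:class}(i), such a point lies in only finitely many sets $Z_k(\supp\nu)$. Hence $\sup_L\phi_{n,L}\to0$ pointwise on $\T'$ as $n\to\infty$.

Suppose that $\mathcal Q_i^{j-1}$ has been constructed. Pass to a subsequence along which its laws $\mathbb P_i$ converge to some $\mathbb P$. Given $\delta>0$, choose $n$ with $\int\sup_L\phi_{n,L}\,d\mathbb P<\delta$. By upper semicontinuity, $\int\phi_{n,L_i}\,d\mathbb P_i<\delta$ for large $i$, provided $L_i\to\infty$ slowly enough.

So, outside a set of measure $\delta\ell(Q_i)^h$, the points covered by $\mathcal Q_i^{j-1}$ lie in no bad cube between $n$ and $n+L_i$ levels below that family. Almost every such point lies in a first bad cube further down. These cubes are disjoint and $L_i$-isolated, and $N(\cdot,Q_i)$ has increased by at most $n$.

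Let $\mathcal Q_i^j$ be a finite subfamily that loses at most another $\delta\ell(Q_i)^h$. Choosing $\delta$ small at each of the $J$ steps gives (iii).
\end{proof}

\subsection{Oscillations of the projections}

A \emph{probe} is a pair $(\psi,\chi)$, where $\psi\in C_c^\infty(\G)$ has integral zero and $\chi$ is the indicator of a Borel subset of $\Theta$. For cubes $R\subseteq Q$ and $\rho>0$ put
$$O(R,Q)=\ell(R)^{-h}\I(\mu_Q,\psi_R;\chi,1),\qquad O_\rho(R,Q)=\ell(R)^{-h}\sum_{r>\rho}\I(\mu_Q,\psi_R;\chi,\gamma_r).$$
The first quantity measures an oscillation of the projections of $\mu_Q$ at the scale of $R$. The second is the contribution of the distant part of $\mu_Q$.

Suppose that $R\subseteq Q\subsetneq Q_0$, that $Q$ is $L$-isolated with $L$ large, and that $\supp\psi_R\subseteq B(z_Q,3\ell(Q))$. Then \eqref{eq:gap} gives
\begin{equation}\label{eq:split}
O(R,Q_0)=O(R,Q)+O_{4^L\ell(Q)}(R,Q_0).
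\end{equation}

\begin{lemma}\label{lem:far}
Given a probe, $N\in\mathbb N$ and $\varepsilon>0$, there is $L$ with the following property. Let $\mathcal R$ be a disjoint family in $Q_0$. Suppose that every $R\in\mathcal R$ satisfies $N(R,Q_0)\le N$, and $|O_{\rho_R}(R,Q_0)|\ge\varepsilon$ for some $\rho_R\ge4^L\ell(R)$. Then $\|\mathcal R\|\le\varepsilon\ell(Q_0)^h$.
\end{lemma}

\begin{proof}
By passing to a subfamily, it suffices to prove the following for every $\varepsilon'>0$. If $\mathcal R$ is finite and $A_\psi$-separated, $|c_R|\le1$, and $L$ is large, then
\begin{equation}\label{eq:far}
\Big|\sum_{R\in\mathcal R}c_R\sum_{r>\rho_R}\I(\mu_{Q_0},\psi_R;\chi,\gamma_r)\Big|\le\varepsilon'\ell(Q_0)^h .
\end{equation}
By Lemma \ref{lem:mult}(ii), replacing $\chi$ by $\chi'\in C_c^\infty(\Omega)$ changes the left side by at most $C9^N\|\chi-\chi'\|_1\ell(Q_0)^h$. Fix $\chi'$, independently of $L$, so that this is at most $\varepsilon'\ell(Q_0)^h/2$.

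For a cube $S\subseteq Q_0$ let
$$\sigma_S=\sum_{R\subseteq S,\ \rho_R<\ell(S)}c_R\psi_R .$$
The terms of \eqref{eq:far} with $r\le\ell(Q_0)$ add up to $\sum_S\I(\mu_{Q_0},\sigma_S;\chi',\gamma_{\ell(S)})$.

After blowing up at $S$, the function $\sigma_S$ is $C_\psi$-bounded, and it is a sum of pieces of integral zero and diameter $O(4^{-L})$. So it tends weakly to zero as $L\to\infty$, uniformly. By Corollary \ref{cor:cont}, the term of $S$ is $o(1)\ell(S)^h$ as $L\to\infty$.

By \eqref{eq:cone}, for large $L$ this term vanishes unless $S$ is bad and $N(S,Q_0)\le N$. Such cubes form at most $N$ disjoint families. So the total is $o(1)N\ell(Q_0)^h$.

Only boundedly many scales $r>\ell(Q_0)$ contribute. They are estimated in the same way, after blowing up at $Q_0$.
\end{proof}

Fix a sequence of probes $(\psi^m,\chi^m)$. We require that it contain all pairs formed by a function from a countable dense set of test functions of integral zero, and by the indicator of a set from a countable base of $\Theta$. Let $\mathcal O_{m,n}(Q)$ be the family of maximal cubes among those $R\subseteq Q$ for which
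$$\supp\psi^m_R\subseteq B(z_Q,3\ell(Q)),\qquad N(R,Q)\le n,\qquad |O(R,Q)|\ge1/n\ \text{ for the $m$-th probe.}$$

\begin{lemma}\label{lem:quiet}
There are $c_1>0$ and a shrinking sequence $Q_n$ such that $\mu(Q_n)\ge c_1\ell(Q_n)^h$ and $\|\mathcal O_{m,n}(Q_n)\|\le\ell(Q_n)^h/n$ for all $m\le n$.
\end{lemma}

\begin{proof}
There are density points of $K'$ arbitrarily close to $x_0$. Taking small cubes around them, we obtain a shrinking sequence $S_i$ with $\mu(S_i)\ge c\ell(S_i)^h$. Call a cube \emph{heavy} if $\mu(Q)\ge c_1\ell(Q)^h$. By \eqref{eq:pack} we can fix $c_1$ so that, in any disjoint family in $S_i$, the cubes that are not heavy have total measure at most $\mu(S_i)/4$.

If the lemma fails, there is $n$ such that every small heavy cube $Q$ near $x_0$ satisfies $\|\mathcal O_{m,n}(Q)\|>\ell(Q)^h/n$ for some $m\le n$. Apply Lemma \ref{lem:gen} to $S_i$, with $J$ large. The constants $c(n),C(n)$ below do not depend on $J$.

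By pigeonholing and passing to a subsequence, we find one $m\le n$ and at least $J/n$ indices $j$ such that
$$\mathcal R_i^j=\bigcup_{Q\in\mathcal Q_i^j}\mathcal O_{m,n}(Q)\qquad\text{satisfies}\qquad\|\mathcal R_i^j\|\ge c(n)\ell(S_i)^h .$$
Write $(\psi,\chi)$ for the $m$-th probe. Each $\mathcal R_i^j$ is a disjoint family, and its cubes satisfy $N(R,S_i)\le N+n$.

By \eqref{eq:split} and Lemma \ref{lem:far}, we have $|O(R,S_i)|\ge1/2n$ on $\mathcal R_i^j$, except on a subfamily $\mathcal R'$ with $\|\mathcal R'\|=o(\ell(S_i)^h)$ as $i\to\infty$. Discard this subfamily and pass to a finite $A_\psi$-separated one. Put
$$\sigma_i=\sum_j\sum_{R\in\mathcal R_i^j}\operatorname{sign}(O(R,S_i))\,\psi_R .$$
Then $\I(\mu_{S_i},\sigma_i;\chi,1)\ge c(n)J\ell(S_i)^h$ for large $i$.

The cubes of $\mathcal Q_i^j$ are bad, so a given cube belongs to at most $n$ of the families $\mathcal R_i^j$. By Lemma \ref{lem:mult} and \eqref{eq:pack},
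$$\int_\Theta\int_\W|I_\theta\sigma_i|^2\le C(n)J\ell(S_i)^h,\qquad |I_\theta\sigma_i|\le C(n)J\,9^{N} .$$
Decompose the projections of $\mu_{S_i}$ as in (A2), with $\eta_i\to0$. The density $b$ satisfies $\|b\|_2^2\le C\ell(S_i)^h$. The Cauchy--Schwarz inequality gives
$$c(n)J\le C(n)\sqrt J+C(n)J\,9^N\eta_i .$$
Letting $i\to\infty$, and then choosing $J$ large, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Apply Lemma \ref{lem:gen}, with $J+1$ generations, to the sequence $Q_i$ of Lemma \ref{lem:quiet}. Pass to a subsequence along which the law of each $\mathcal Q_i^j$ converges to some $\mathbb P^j$.

\emph{Step 1: for $j\ge1$, the measure $\mathbb P^j$ is concentrated on $\mathscr K$.} Properties (K1) and (K2) hold because the cubes of $\mathcal Q_i^j$ are $L_i$-isolated and bad.

Fix one of the probes $(\psi^m,\chi^m)$. Let $\gamma\in C_c(\R)$ be equal to $1$ on a sufficiently large interval. The functional $\mathcal N(\nu)=\I(\nu,\psi^m;\chi^m,\gamma)$ is continuous on $\mathfrak X$. By \eqref{eq:gap}, for $Q\in\mathcal Q_i^j$ and large $i$,
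$$\mathcal N(\mathsf b(Q))=O(Q,Q_i)-O_{4^{L_i}\ell(Q)}(Q,Q_i).$$
Both terms tend to zero in measure with respect to the laws: the first by Lemma \ref{lem:quiet} and \eqref{eq:pack}, the second by Lemma \ref{lem:far}. So $\mathcal N=0$ holds $\mathbb P^j$-almost everywhere.

By (K1), $\mathcal N(\nu)=\I(\nu,\psi^m;\chi^m,1)$, and $\theta\mapsto\int I_\theta\psi\,d\nu$ is continuous. Letting $m$ vary, we see that $\mathbb P^j$-almost every $\nu$ satisfies $\int I_\theta\psi\,d\nu=0$ for all $\theta\in\Theta$ and all test functions $\psi$ of integral zero. This is (K3).

\emph{Step 2: a positive test function.} Fix a non-negative $\varphi\in C_c^\infty(B(0,1))$ with integral one. Choose an $A_\varphi$-separated subfamily $\mathcal R_i\subseteq\mathcal Q_i^{J+1}$ with $\|\mathcal R_i\|\ge c\ell(Q_i)^h$, and put $\sigma_i=\sum_{R\in\mathcal R_i}\varphi_R$. Here and below, $c$, $C$ and $\delta$ do not depend on $J$.

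By Lemma \ref{lem:mult}(ii), $I_\theta\sigma_i\le C9^N$. Choose $\chi\in C_c^\infty(\Omega)$ with $\chi\ge1_\Theta$ and $9^N\int(\chi-1_\Theta)\le1$. By (A2), for large $i$,
\begin{equation}\label{eq:upper}
\I(\mu_{Q_i},\sigma_i;\chi,1)\le\Lambda|\Theta|\int\sigma_i+C9^N\Big(\eta_i+\int(\chi-1_\Theta)\Big)\ell(Q_i)^h\le C\ell(Q_i)^h .
\end{equation}

\emph{Step 3: each generation contributes.} Let $1\le j\le J$. For $Q\in\mathcal Q_i^j$, let $\sigma_Q$ be the sum of the functions $\varphi_R$ with $R\in\mathcal R_i$ and $R\subseteq Q$. By \eqref{eq:pack} there is $\delta>0$ such that the cubes with $\int\sigma_Q\ge\delta\ell(Q)^h$ form a family $\mathcal S_i^j$ with $\|\mathcal S_i^j\|\ge c\ell(Q_i)^h$.

Let $\gamma$ be given by Proposition \ref{prop:sheets} for $\delta$ and $C_1=C_\varphi$. By Step 1, the blow-ups $\mathsf b(Q)$ approach $\mathscr K$ in measure. The weight $\chi$ is smooth and fixed, so Corollary \ref{cor:cont} and Proposition \ref{prop:sheets} give, for large $i$,
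$$\sum_{Q\in\mathcal Q_i^j}\I\big(\mu_{Q_i},\sigma_Q;\chi,\gamma(\cdot/\ell(Q))\big)\ge c\,\ell(Q_i)^h .$$
If $Q,Q'$ are nested cubes of different generations and $i$ is large, then $\gamma(\cdot/\ell(Q))$ and $\gamma(\cdot/\ell(Q'))$ have disjoint supports. Summing over $j$, we obtain
$$\I(\mu_{Q_i},\sigma_i;\chi,1)\ge cJ\ell(Q_i)^h .$$
For large $J$ this contradicts \eqref{eq:upper}.
\end{proof}

\subsection{The projection theorem}

\begin{corollary}\label{cor:T}
Every measure in $\T$ is rectifiable.
\end{corollary}

\begin{proof}
Otherwise some $\nu\in\T$ gives positive measure to a compact purely unrectifiable set $K'\subseteq\supp\nu$. By Proposition \ref{prop:tangents} and Egorov's theorem, we may assume that $\nu_{x,r}$ approaches $\T_0$ uniformly for $x\in K'$ as $r\to0$.

Let $B$ be a closed ball containing $K'$ in its interior. Put $\mu=\nu\llcorner B$ and $K=B\cap\supp\nu$. By Lemma \ref{lem:class}(ii), Proposition \ref{prop:transfer} applies with $\T'=\T_0$, and gives a contradiction.
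\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, 1.$\Rightarrow$2.]
If $E$ is not purely unrectifiable, then $|P_e(E)|>0$ for almost every $e$, by (F2).

Conversely, suppose that $E$ is purely unrectifiable and that $|P_e(E)|>0$ for a set of directions of positive measure. Put $\mu_0=\Hh\llcorner E$. By (F1), $(P_e)_\#\mu_0$ dominates a fixed multiple of Lebesgue measure on $P_e(E)$. So the measure $(P_e)_\#\mu_0\,de$ on the space of oriented horizontal lines has a non-zero absolutely continuous part. Choose a Borel set $\mathcal G$ of lines on which this measure has positive mass and bounded density. Let $G_x$ be the set of directions of the lines of $\mathcal G$ through $x$.

By Lusin's theorem and the density bounds, there is a compact set $K\subseteq E$ of positive measure with the following properties. The map $x\mapsto1_{G_x}\in L^1$ is continuous and non-zero on $K$. Moreover $cr^h\le\mu_0(B(x,r))\le Cr^h$ for all $x\in K$ and $r\le r_0$.

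Let $\mu$ be a $1$-bounded positive multiple of $\mu_0\llcorner K$. By the density theorem and Egorov's theorem, there is a compact set $K'\subseteq K$ of positive measure on which $r^{-h}\mu_0(B(x,r)\setminus K)\to0$ uniformly. Hence there is $a>0$ such that every limit $(\nu,F)$ of blow-ups of $(\mu,K)$, centered on $K'$ and with radii tending to zero, satisfies $\nu(B(p,r))\ge ar^h$ for all $p\in F$ and $r>0$. In particular $F=\supp\nu$.

Choose $x_0\in\supp(\mu\llcorner K')$, and let $X$ be a density point of $G_{x_0}$. Passing to the coordinates $(w,\theta)\in\W\times(X+W)$, with $|\theta-X|\le1$, changes densities by bounded factors. So in these coordinates the projections of $\mu$ have density at most some $\Lambda$ on $\mathcal G$.

The numbers $a,\Lambda$ determine $\kappa$ and $\Omega$. Choose $\Theta\subset\Omega$ among the directions in $G_{x_0}$. Since $|\Theta\setminus G_x|\to0$ as $x\to x_0$ in $K$, condition (A2) holds.

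By (A2), the projections of every limit measure in (A1) have density at most $\Lambda$ for almost every $\theta\in\Theta$. By continuity on compactly supported pieces, this holds for every $\theta\in\Theta$. So (A1) holds with $\T'=\T$.

By Corollary \ref{cor:T} and Proposition \ref{prop:transfer}, $K'$ is not purely unrectifiable. This is a contradiction, because $K'\subseteq E$.
\end{proof}

\section{Groups with a Heisenberg quotient}\label{sec:example}

Write $\mathbb H^1=\R^3$, with product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+\frac12(xy'-yx'))$. Identify $\W=\{x=0\}$ with $\R^2$. For small $\epsilon>0$ and $i=0,1$ put
$$\iota_i(w)=(i\epsilon,0,0)\cdot w,\qquad \xi_0(y,z)=z-\tfrac12\epsilon y,\qquad\xi_1(y,z)=z+\tfrac12\epsilon y .$$
The horizontal line of direction $\theta=(1,b)$ through $\iota_0(y,z)$ meets the plane $\{x=\epsilon\}$ at $\iota_1(y',z')$, where
\begin{equation}\label{eq:polar}
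y'=y+\epsilon b,\qquad \xi_1(y',z')=\xi_0(y,z).
\end{equation}
The second identity does not involve $b$. It expresses the classical pairing of conjugate lines in a linear line complex. It lets us move a strip from one plane to the other without changing the set of horizontal lines that meet it.

\begin{proof}[Proof of Proposition \ref{prop:example}]
\emph{The pattern.} Let $S=[-\frac12,\frac12]^2$ and $S^-=[-\frac12+\sqrt\epsilon,\frac12-\sqrt\epsilon]^2$. Consider the unions of strips
$$\Sigma_i=\xi_i^{-1}\big([i\epsilon^2,(i+1)\epsilon^2]+2\epsilon^2\mathbb Z\big).$$
A \emph{block} is a translate of $\delta_{\epsilon/2}S$ contained in $\Sigma_i\cap S^-$. Tile $\W$ by lattice translates of $\delta_{\epsilon^2}S$. The \emph{children} of $S$ are the sets $\iota_i(T)$, where $T$ is a tile contained in a block of $\Sigma_i$.

The function $\xi_i$ varies by $\epsilon^2/2$ on a translate of $\delta_{\epsilon/2}S$, and by at most $\epsilon^3$ on a tile. Hence every tile contained in $\Sigma_i$, and at Euclidean distance at least $\epsilon$ from the complement of $S^-$, lies in a block. We deduce three properties.
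\begin{itemize}
\item[(a)] The children have total area $1-O(\sqrt\epsilon)$.
\item[(b)] If $|b|\le\epsilon^{-1/2}$, their images under $\Pi_\theta$ are non-overlapping subsets of $S$, with the same areas. This follows from \eqref{eq:polar}.
\item[(c)] For $\epsilon^2\le r\le1$, the children within distance $Cr$ of a given child have total area at least $cr^3$. For $r\le2\epsilon$ use a block containing that child. For larger $r$ use the periodicity of the strips.
\end{itemize}

\emph{The set in $\mathbb H^1$.} Each child is the image of $S$ under a dilation followed by a left translation, and these maps preserve directions. Iterate the pattern, using $\epsilon_j=4^{-j}\epsilon_0$ at step $j$, with $\epsilon_0$ small. The pieces of step $j$ have size $r_j=\epsilon_1^2\cdots\epsilon_j^2$. Their unions converge to a compact set $E$.

Let $\nu$ be the measure on $E$ obtained by choosing children uniformly and independently. By (a), each piece of step $j$ carries mass comparable to $r_j^3$.

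Let $r_j\le r\le r_{j-1}$. The pieces of step $j$ lie in the planes $x=\sum_{k\le j}i_kD_k$, where $i_k\in\{0,1\}$ and $D_k=r_k/\epsilon_k$. A ball of radius $Cr$ meets at most two of these planes, and by (b) the pieces in one plane do not overlap. Together with (c), this shows that $\nu(B(p,r))\simeq r^3$ for $p\in E$. So $E$ is Ahlfors regular.

For $|b|\le1$, the projections of the successive steps are nested compact sets by (b). Their areas are bounded below by (a). Hence $|\Pi_\theta(E)|>0$.

Call a child \emph{central} if it lies in $\iota_0([-\frac14,\frac14]^2)$. A central child is within distance $C\epsilon$ of a child in the other plane. By the Borel--Cantelli lemma, $\nu$-almost every point descends from a central child at infinitely many steps $j$.

At such a point, blow up $E$ along the corresponding scales $D_j$. Since $r_j/D_j\to0$, some limit contains a translate of $\delta_{1/2}S$ in $\W$, together with a point outside $\W$. This limit lies in no vertical hyperplane. By (F2), $E$ is purely unrectifiable.

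\emph{Lifting.} Let $\pi:\G\to\mathbb H^1$ be a quotient map, and put $\tilde E=\pi^{-1}(E)$. Integrating the Haar measures of the fibers against $\nu$ gives a measure on $\tilde E$ that is Ahlfors $h$-regular up to scale one. The blow-ups of $\tilde E$ are the preimages of those of $E$. So $\tilde E$ is purely unrectifiable, again by (F2).

If $\pi(e)$ is a non-zero multiple of some $(1,b)$ with $|b|\le1$, then $\tilde E\cdot\R e=\pi^{-1}(E\cdot\R\pi(e))$ has positive Haar measure. So $|P_e(\tilde E)|>0$. The intersection of $\tilde E$ with a sufficiently large open ball has all the required properties.
\end{proof}

This also proves 2.$\Rightarrow$1. in Theorem \ref{thm:main}.

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:measures}]
By the density bounds, $\phi$ is concentrated on countably many compact sets $E$, on each of which it is comparable to $\Hh$. The measure $\phi$ is asymptotically doubling, so Lebesgue's differentiation theorem holds for it. In particular every Borel subset of such a set $E$ has positive lower density at almost all of its points.

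The homogeneous subgroups of dimension $h$ are the vertical hyperplanes, and they have horizontal complements. For such tangents, the equivalence of 1. and 2. is proved in \cite[Section 5]{AM}.

Assume 2. By Fubini's theorem, almost every $e$ is transversal to the tangent hyperplane at $\phi$-almost every point. So 3. follows from (F2). The implication 3.$\Rightarrow$4. is immediate.

Finally, if 2. fails, one of the sets $E$ has a purely unrectifiable Borel subset $A$ with $\phi(A)>0$. By Theorem \ref{thm:main}, $|P_e(A)|=0$ for almost every $e$. So 4. fails.
\end{proof}

The same argument gives the analogue of Federer's structure theorem.

\begin{corollary}
Let $\G$ have step two and no quotient $\mathbb H^1$. Every Borel set of finite $\Hh$ measure with positive lower density almost everywhere is the union of a set covered by countably many $C^1_{\rm H}$ hypersurfaces and a set missed by almost every horizontal line.
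\end{corollary}

\begin{proof}
Remove countably many hypersurfaces that cover as much of the measure as possible. The remainder is purely unrectifiable, and by the density theorem it has positive lower density almost everywhere. Apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
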